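\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def \C{{\mathbb C}}
\def \Z{{\mathbb Z}}
\def \Q{{\mathbb Q}}
\def \F{{\mathbb F}}
\def \p{{\mathbb P}}
\def \cO{{\cal O}}
\def \cE{{\cal E}}
\def \cL{{\cal L}}
\def \cM{{\cal M}}
\def \cN{{\cal N}}
\def \irr{{\rm irr}}
\def \Pic{{\rm Pic}}

\begin{document}
\title{K3 surfaces with degree of irrationality three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

{\bf 1. Introduction}

\

Let $X$ be a complex projective surface. Its {\it degree of irrationality}
$\irr(X)$ is the smallest degree of a dominant rational map
$X\dashrightarrow \p^2$. Suppose that $X$ is a K3 surface of {\it genus} $g$,
that is, it carries a primitive ample class $L$ with $L^2=2g-2$, and that
$\Pic(X)=\Z L$. If $g=2$, then $X$ is a double plane. If $g\geq 3$, then $X$
has no birational involution (\cite{Hu}, chapter 15), so $\irr(X)\geq 3$.

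One would like to know for which $g$ this bound is attained. It is conjectured
in \cite{BDELU} that the degree of irrationality of a very general K3 surface
is unbounded as $g$ grows; see \cite{CM} for a survey. Moretti \cite{Mo} shows
that $\irr(X)=3$ for $g=3,4,6$. Moretti and Rojas \cite{MR} prove that
$\irr(X)\leq 4$ for every K3 surface of genus at most 14. For $g=7,8,9,11$ they
also exclude, on a very general surface, the maps of degree three given by
sections of $L$. However, a map can be given by any multiple of $L$, with base
points of any multiplicity. The value $4$ in genus five is stated in the
preprint \cite{Sm}, which we do not use, and for $g\geq 7$ we have found in the
literature no lower bound better than 3. The analogous question for abelian
surfaces was settled by Martin \cite{Ma} and by Huang, Jiang and Yang
\cite{HJY}, using the group law. K3 surfaces with $\irr(X)=2$ are described
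in \cite{BCCD}.

In this article, we answer the question for very general K3 surfaces of every
genus. We begin with arbitrary surfaces of Picard number one, and prove in
Section 3 the following

\

{\bf Theorem 1:} {\it Let $X$ be a K3 surface of Picard number one and genus
$g$. If $\irr(X)=3$, then either $g\in\{3,4,6\}$, or
$$g\in\{5,8,9,10,12,14,16,17,19,20,23,28,63\}.$$}

We do not know which genera of the second list really occur.

Here is the argument in the simplest situation. Suppose that, after blowing up
$n$ points of $X$, our map becomes a finite morphism $\phi:Y\rightarrow\p^2$ of
degree three, branched along a curve of degree $2\delta$. Write
$\phi^*\cO(1)=aL-\sum k_iE_i$, where the $E_i$ are the exceptional curves, so
that $K_Y=\sum E_i$. Hurwitz' formula, pushed down to the plane, and the
computation of $K_Y^2$ and $\chi(\cO_Y)$ for a triple cover give
$$\sum k_i=2\delta-9,\qquad n=3-\frac{(\delta-6)(\delta-9)}{2}.$$
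So $5\leq\delta\leq 10$, and there are finitely many possibilities for
$a^2L^2=3+\sum k_i^2$. The values $\delta=5,6,7$ give $g=3,4,6$. Computations
of this kind are used in \cite{FPV} to classify triple planes with $p_g=q=0$.

In general the map contracts curves, the branch curve is very singular, and
one has to choose a better birational model of the plane. The important point
is that a curve of negative self-intersection on a blow-up of $X$ is either
exceptional or comes from a curve with points of high multiplicity, and in the
second case it meets the ramification divisor many times (Lemma 5). This
allows us to run a minimal model program downstairs without contracting any
curve of $X$. We end up with the plane or a Hirzebruch surface, and with four
numerical types of triple covers besides the three above.

In the last two sections we show that each of these four types occurs for at
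most 18 of the 19 moduli of $X$. This gives our main result.

\

{\bf Theorem 2:} {\it A very general K3 surface $X$ of genus $g$ has
$\irr(X)=3$ if and only if $g=3$, $4$ or $6$. For $g=5$ and for all $g\geq 7$
one has $\irr(X)\geq 4$, with equality for $g=5$ and $7\leq g\leq 14$.}

\

Thus the degree of irrationality of a very general K3 surface is now known in
all genera up to 14. By Theorem 1 and \cite{MR}, it equals four for
{\it every} K3 surface of Picard number one and genus 7, 11 or 13.

\

{\bf 2. Some remarks on triple covers}

\

From now on $\Pic(X)=\Z L$, $L^2=2d=2g-2$ and $g\geq 5$. We fix a rational map
$X\dashrightarrow\p^2$ of degree three. For the singularities of surfaces and
the minimal model program we refer to \cite{KM}.

Let $S$ be a normal projective surface, birationally identified with our
plane, and let $\phi:Y_S\rightarrow S$ be its normalization in $\C(X)$. The
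branch divisor $B$ is the direct image of the ramification divisor. Its
coefficients are 1 or 2, the value 2 meaning complete ramification. By
Hurwitz' formula,
$$\phi_*K_{Y_S}\sim 3K_S+B.$$
We call $S$ a {\it model} if the birational map $\pi:Y_S\dashrightarrow X$ is
a morphism. Models exist: take $S$ resolving the map from $\p^2$ to the third
symmetric power of $X$ given by the fibers. A normal surface with a birational
morphism onto a model is again a model. If $S$ is a model, then $Y_S$ has
rational singularities, because it maps birationally onto a smooth surface.

Let us say that a curve $C$ on a model is {\it negligible} if $\pi$ contracts
all the curves lying over $C$. A birational contraction of a negligible curve
produces another model.

Suppose now that $S$ is a smooth model, and put $K=K_S$. We have
$\phi_*\cO_{Y_S}=\cO_S\oplus\cE^\vee$ with $\cE$ locally free of rank two.
Put $\delta=c_1(\cE)$, so that $B\sim 2\delta$. Let
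$p:P=\p(\cE)\rightarrow S$ be the projective bundle, with
$p_*\cO(\xi)=\cE$. Over the locus where it is Gorenstein, a triple cover
embeds in $P$ as a divisor of class $3\xi-p^*\delta$ (\cite{Mi}, \cite{CE}).
For us this locus is the complement of a finite set; let $\hat Y\subset P$ be
the closure of that divisor. The sheaf $p_*\cO_{\hat Y}$ is an extension of
$\cE^\vee$ by $\cO_S$, hence locally free and equal to $\phi_*\cO_{Y_S}$. So
there is a birational morphism $\hat Y\rightarrow Y_S$.

Let $Y$ be the minimal resolution of $\hat Y$. We keep the names $\phi$ and
$\pi$ for its maps to $S$ and $X$, and denote by $R$ the ramification divisor
of $\phi:Y\rightarrow S$. The map $\pi$ is the blow-up of $n$ points
$p_1,\dots,p_n$, possibly infinitely near. Denote by $E_i$ the total
transforms of the exceptional curves, and write $L$ for $\pi^*L$. The classes
$L,E_1,\dots,E_n$ form an orthogonal basis of $\Pic(Y)$, and $K_Y=\sum E_i$.
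Three classes on $S$ will be used constantly:
$$G=2\delta+3K=\phi_*K_Y,\qquad A=\delta+3K,\qquad T=2\delta+5K.$$

{\bf Lemma 1:} {\it The surface $\hat Y$ has only rational double points, and
$R\sim\xi|_Y$. In particular $K_Y\cdot\Gamma\geq 0$ for every curve $\Gamma$
contracted by $\phi$. Moreover,
$$A\cdot(A-K)=6-2n,\qquad \chi(A)=4-n,\qquad T^2=K^2+24-8n.$$}

{\it Proof:} By adjunction $\omega_{\hat Y}=\cO(\xi+p^*K)$, and this bundle is
generated, locally over $S$, by sections of its direct image. Such a section
is a 2-form on an open subset of $Y_S$, regular outside a finite set. As $Y_S$
has rational singularities, it is regular on any resolution. So the Gorenstein
surface $\hat Y$ is normal with canonical singularities, and
$K_Y=\xi+\phi^*K$.

Computing on $P$, we find
$$-n=K_Y^2=3K^2+4K\cdot\delta+2\delta^2-3c_2(\cE).$$
On the other hand, $\chi(\cO_Y)=2$ means that $\chi(\cE^\vee)=1$, that is,
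$c_2(\cE)=1+\delta\cdot(\delta+K)/2$. Eliminating $c_2(\cE)$ gives the first
formula. The other two follow by Riemann--Roch and from $T=2A-K$.

\

For $M\in\Pic(S)$, let $a(M)$ be the coefficient of $L$ in $\phi^*M$. This
linear form is non-negative on effective divisors, and it vanishes on a curve
exactly when the curve is negligible. Let $\rho$ be the Picard number of $S$,
and let
$$r=n+1-\rho$$
be the rank of the kernel of $\phi_*:\Pic(Y)\rightarrow\Pic(S)$.

\

{\bf Lemma 2:} {\it Let $r_0$ be the rank of the kernel of $\phi_*$ on the
span of the $E_i$. Then $r\geq r_0+1$.}

\

{\it Proof:} Otherwise $L$ is orthogonal to the kernel of $\phi_*$, so that
$3L=\phi^*\phi_*L$. Since $\Pic(S)$ is unimodular, there is a class $D$ with
$a(M)=D\cdot M$ for all $M$, and the projection formula gives
$\phi_*L=2dD$. Taking squares in $3L=2d\,\phi^*D$, we obtain $2dD^2=3$, which
is absurd.

\

The next two lemmas will serve only in Section 5.

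\

{\bf Lemma 3:} {\it Let $Z$ be an effective divisor on $Y$ with negative
definite support, and $\cM$ a line bundle of degree $\leq 0$ on each component
of $Z$. Then $H^0(Z,\cM(Z)|_Z)=0$.}

\

{\it Proof:} Choose a component $\Gamma$ with $Z\cdot\Gamma<0$. Then $\cM(Z)$
has no sections on $\Gamma$, and the kernel of the restriction to $\Gamma$ is
$\cM(Z-\Gamma)|_{Z-\Gamma}$. We conclude by induction.

\

{\bf Lemma 4:} {\it Let $M\in\Pic(S)$ and let $Z\geq 0$ be a divisor on $Y$.
Then $h^0(\phi^*M-K_Y+Z)$ is zero if $a(M+\phi_*Z)<a(G)$, and at most one if
$a(M+\phi_*Z)=a(G)$.}

\

{\it Proof:} We have $Z\leq\phi^*\phi_*Z+Z'$ with $Z'$ effective and
contracted by $\phi$. By Lemmas 1 and 3, adding $Z'$ to
$\phi^*(M+\phi_*Z)-K_Y$ gives no new sections. So we may suppose that $Z=0$.
Pushing forward the resolution of $\cO_{\hat Y}$ on $P$, one finds
$$\phi_*\cO_Y(2R)=S^2\cE,\qquad
\phi_*\cO_Y(-R)=S^2\cE^\vee=S^2\cE(-2\delta).$$
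Since $R=K_Y-\phi^*K$, this gives
$$h^0(\phi^*M-K_Y)=h^0(S^2\cE(M-K-2\delta))=h^0(2K_Y+\phi^*(M-G)).$$
The last space embeds in $H^0(X,a(M-G)L)$.

\

We now come to the main local estimate. It is needed on singular models too.
Recall that a surface with rational singularities is $\Q$-factorial.

\

{\bf Lemma 5:} {\it Let $S$ be a model with rational singularities, and
$C\subset S$ a smooth rational curve with $C^2<0$. If $C$ is not negligible,
then $(5K_S+B)\cdot C\geq 0$.}

\

{\it Proof:} Write $\phi^*C=\sum m_j\Gamma_j$ on $Y_S$, and let $t_j$ be the
degree of $\Gamma_j$ over $C$, so that $\sum m_jt_j=3$. The projection formula
gives
$$(3K_S+B)\cdot C=\sum m_jK_{Y_S}\cdot\Gamma_j.$$
There is a nef and big class on $S$ orthogonal to $C$, so $\Gamma_j^2<0$ by
the Hodge index theorem. Let $\Gamma_j'$ be the strict transform of $\Gamma_j$
on the minimal resolution $X'$ of $Y_S$, which is a blow-up of $X$. Then
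$\Gamma_j'^2<0$, and $K_{Y_S}\cdot\Gamma_j\geq K_{X'}\cdot\Gamma_j'$ by
minimality.

If $\Gamma_j'$ is exceptional over $X$, then $K_{X'}\cdot\Gamma_j'\geq -1$.
Otherwise it is the strict transform of a curve in $|aL|$, $a\geq 1$, with
multiplicities $k_i\geq 0$ at the points blown up. Then
$\sum k_i^2>2da^2\geq 8$, so
$$K_{X'}\cdot\Gamma_j'=\sum k_i\geq 3.$$
If in addition $t_j=1$, then $\Gamma_j'$ maps isomorphically onto $C$.
Adjunction gives $\sum k_i(k_i-1)=2da^2+2\geq 10$, whence $\sum k_i\geq 4$.

By assumption, some $\Gamma_j'$ is not exceptional. If $t_j\geq 2$ for this
curve, then $(3K_S+B)\cdot C\geq 3-1$. If $t_j=1$, then
$(3K_S+B)\cdot C\geq 4-2$. Finally $K_S\cdot C\geq -1$, as one sees on the
minimal resolution of $S$. The lemma follows.

\

On a smooth model, let us call a $(-2)$-curve $\Gamma$ {\it special} if
$\delta\cdot\Gamma<0$.

\

{\bf Lemma 6:} {\it Let $S$ be a smooth model.

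a) A smooth rational curve $\Gamma$ with $\Gamma^2=-m<0$ satisfies
$\delta\cdot\Gamma\geq -m$.

b) A special curve $\Gamma$ is negligible, and $\delta\cdot\Gamma=-1$.

c) If $S$ contains $s$ special curves, no three of them through a point, then
$r\geq 1+s/2$.}

\

{\it Proof:} Part a) holds because the coefficients of $B$ are at most 2. If
equality holds in a), then $\Gamma$ is a connected component of $B$ over which
$\phi$ is completely ramified. A small loop around $\Gamma$ then has monodromy
of order three. For $m=2$ this is impossible, since the loop has order two in
a punctured tubular neighbourhood of $\Gamma$. So a special curve has
$\delta\cdot\Gamma=-1$ and $T\cdot\Gamma=-2$, and it is negligible by Lemma 5.
This proves b).

For a special curve, $(\phi^*\Gamma)^2=-6$ and
$K_Y\cdot\phi^*\Gamma=G\cdot\Gamma=-2$. So $\phi^*\Gamma$ is not a multiple of
a single smooth rational curve, and it has at least two components. A
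component which maps onto $\Gamma$ lies over no other special curve. A
component which maps to a point lies over at most two of them. The inverse
image of our $s$ curves thus has at least $s+s/2$ components. They are
$\pi$-exceptional and linearly independent, and their direct images span a
space of dimension $s$. Hence $r_0\geq s/2$, and c) follows from Lemma 2.

\

{\bf 3. Proof of Theorem 1}

\

In the rest of the paper $g\geq 5$ and $g\neq 6$. By a {\it ruling} we mean a
fibration with general fiber $\p^1$.

\

{\bf Lemma 7:} {\it Let $F$ be a fiber of a ruling on a smooth model. Then
$A\cdot F\geq 0$. If $A\cdot F=0$, then $a(F)=1$ and $2d\leq 26$. If moreover
$n\leq 4$, then $\phi^*F=L-\sum k_iE_i$, where the non-zero $k_i$ form one of
the collections
$$(3,1,1,1),\quad(3,2,1),\quad(3,3),\quad(4,1,1),\quad(5,1),$$
with $g=7,8,10,10,14$ respectively.}

\

{\it Proof:} Write $\phi^*F=aL-\sum k_iE_i$. This class is nef and non-zero,
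so $a\geq 1$ and $k_i\geq 0$. We have
$$\sum k_i=G\cdot F=2A\cdot F+6,\qquad \sum k_i^2=2da^2.$$
The ruling has a section $\sigma$, and $\phi^*F\cdot\phi^*\sigma=3$, so some
$k_i$ is odd. If $A\cdot F<0$, it follows that $2da^2\in\{2,4,6,10\}$,
contrary to our assumption on $g$. If $A\cdot F=0$, it follows that
$2da^2\leq 26$, so $a=1$. The list consists of the partitions of 6 into at
most four parts, not all even, except $(2,2,1,1)$, which gives $g=6$.

\

{\bf Proposition 1:} {\it There is a smooth model with $\rho\leq 3$.}

\

{\it Proof:} Start with a smooth model on which the support of $B$ has simple
normal crossings, and run the minimal model program for the klt pair
$(S,B/5)$. The surfaces which occur have rational singularities, so every
contracted curve is smooth and rational. By Lemma 5 it is negligible, so all
these surfaces are models. Let $\bar S$ be the last one, $\bar B$ its branch
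divisor, and $\bar T=5K_{\bar S}+\bar B$. From now on $\mu:S\rightarrow\bar S$
denotes its minimal resolution.

By Lemma 7, every ruling on $S$ has $T\cdot F=2A\cdot F+2>0$. So $\bar S$ is
not a Mori fiber space over a curve. Thus either $\bar T$ is nef, or $\bar S$
has Picard number one. In both cases $\bar T^2\geq 0$.

Write $T=\mu^*\bar T+\Delta$, where
$$\Delta=5(K-\mu^*K_{\bar S})+(B-\mu^*\bar B)=\sum z_\Gamma\Gamma$$
is $\mu$-exceptional. It is effective, because the corresponding divisor on
our initial surface is effective and that surface dominates $S$. The
discrepancies on a minimal resolution are $\leq 0$, and that of a $(-3)$-curve
is $\leq -1/3$. So $z_\Gamma\leq 2$ for all $\Gamma$, and $z_\Gamma\leq 1/3$
if $\Gamma^2=-3$.

The exceptional curves of $\mu$ are smooth and rational, with normal
crossings. If $\Gamma^2=-m$, Lemma 6 a) gives $T\cdot\Gamma\geq 3m-10$. So
$T\cdot\Gamma$ can be negative only for a $(-3)$-curve, where it is at least
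$-1$, or for a special curve, where it is $-2$. If $s$ is the number of
special curves contracted by $\mu$, we obtain
$$-\Delta^2=-\Delta\cdot T\leq 4s+\frac{\rho-1}{3}.$$
On the other hand, $K^2=10-\rho$ and $n=r+\rho-1$, so Lemmas 1 and 6 c) give
$$T^2=42-9\rho-8r\leq 34-9\rho-4s.$$
Therefore
$$0\leq\bar T^2=T^2-\Delta^2\leq 34-9\rho+\frac{\rho-1}{3},$$
and $\rho\leq 3$.

\

{\bf Proposition 2:} {\it There is a smooth model of one of the following
types, where $\ell$ is a line and $F$ is a fiber of the ruling:

{\rm (I)} $S=\p^2$, $A=-\ell$, $n=4$;

{\rm (II)} $S=\F_2$, $A=-F$, $n=4$, and the negative section is special;

{\rm (III)} $S=\p^2$ or $S=\F_e$ with $e\leq 3$, $A=0$, $n=3$;

{\rm (IV)} $S=\p^2$, $A=\ell$, $n=1$.}

\

{\it Proof:} Take the model of Proposition 1 and contract negligible
$(-1)$-curves as long as there are any. Every $(-1)$-curve $C$ which remains
has $a(C)\geq 1$. By Lemma 5 it has $\delta\cdot C\geq 3$, that is,
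$A\cdot C\geq 0$. Together with Lemma 6, this shows that $A$ is non-negative
on all smooth rational curves of negative self-intersection, except the
special ones, on which it has degree $-1$.

As $\rho\leq 3$, the surface $S$ is toric. So a nef class $M$ has
$\chi(M)=h^0(M)\geq 1$, with equality only for $M=0$. We shall also use that
$\chi(M)=\chi(M-\Gamma)$ if $\Gamma$ is a smooth rational curve with
$M\cdot\Gamma=-1$. Finally, $\chi(A)=4-n=5-\rho-r$, where $r\geq 1$, and
$r\geq 2$ if there is a special curve.

Suppose first that $\rho=3$. Then $S$ has a ruling with one singular fiber
$C_1+C_2$, and a negative section $\sigma$ meeting $C_1$. These three curves
generate the cone of curves. Since $a(F)=a(C_1)+a(C_2)\geq 2$, Lemma 7 gives
$A\cdot F\geq 1$. If $\sigma$ is not special, then $A$ is nef and non-zero,
whereas $\chi(A)\leq 1$. If $\sigma$ is special, then $\chi(A)\leq 0$. But
$A-\sigma$ is nef when $A\cdot C_1\geq 1$, and $A-\sigma-C_1$ is nef when
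$A\cdot C_1=0$. In each case this nef class has the same Euler characteristic
as $A$. These contradictions show that $\rho\neq 3$.

Let now $S=\F_e$, with a section $\sigma$ such that $\sigma^2=-e$. If $\sigma$
is special, then $e=2$ and $\chi(A)\leq 1$. The inequality $A\cdot F\geq 1$
would make $A-\sigma$ nef and non-zero. So $A\cdot F=0$ and $A=-F$, which is
type (II).

If $\sigma$ is not special, then $A$ is nef (for $e=0$, apply Lemma 7 to both
rulings), and $\chi(A)\leq 2$. So $A$ is zero or a fiber of a ruling. If
$A=0$, then $\delta\cdot\sigma=-3(e-2)$, so $e\leq 3$ by Lemma 6 a), and we
have type (III). If $A=F$, then $n=2$ and $G^2=(2F-3K)^2=96$. The class
$v=3K_Y-\phi^*G$ is orthogonal to $\phi^*\Pic(S)$, and
$v^2=-18-3G^2=-306$. The lattice $\phi^*\Pic(S)\oplus\Z v$ has finite index in
$\Pic(Y)$. Comparing discriminants, we see that $9\cdot 306$ is $2d$ times a
square, so 17 divides $d$. This contradicts Lemma 7.

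It remains to consider $S=\p^2$, where we regard $\delta$ as an integer. Write
$H=\phi^*\ell=aL-\sum k_iE_i$. Each $E_i$ contains a $(-1)$-curve, which is
not contracted by $\phi$ (Lemma 1). So all the $k_i$ are positive, and
$$\sum k_i=2\delta-9,\qquad 2da^2=3+\sum k_i^2.\eqno(1)$$
By Lemmas 1 and 2, $n=3-(\delta-6)(\delta-9)/2\geq 1$. Thus
$\delta=5,6,7,8,9,10$, with $n=1,3,4,4,3,1$ respectively. For $\delta=5,6,7$
the $k_i$ must be $(1)$, $(1,1,1)$, $(2,1,1,1)$. Then $2da^2=4,6,10$, which we
have excluded. The other three values of $\delta$ give types (I), (III) and
(IV).

\

{\it Proof of Theorem 1:} Let $\irr(X)=3$ and $g\notin\{3,4,6\}$. Then
$g\geq 5$, so Proposition 2 applies.

For type (I), equations (1) give $2da^2\in\{16,18,22\}$. So $a=1$ and
$g\in\{9,10,12\}$.

For type (II), write $\phi^*\sigma=\sum c_iE_i$. We have $\sum c_i^2=6$ and
$\sum c_i=2$, so that up to order
$$(c_1,\dots,c_4)=(2,1,-1,0).\eqno(2)$$
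Since $\sum c_ik_i=\phi^*\sigma\cdot\phi^*F=3$, the four numbers $k_i$ of
Lemma 7 are not all odd. Hence $g\in\{8,10,14\}$.

For type (III) on $\F_e$, Lemma 7 again gives $g\in\{8,10,14\}$. On $\p^2$,
the partitions of 9 into three parts give $2da^2\in\{30,32,36,38,44,54\}$, so
$g\in\{5,16,17,19,20,23,28\}$.

For type (IV) we have $k_1=11$ and $2da^2=124$, so $a=1$ and $g=63$.

\

{\bf 4. Counting moduli}

\

Consider a model as in Proposition 2. The normal bundle of $\hat Y$ in $P$
pulls back to
$$\cN=3R-\phi^*\delta=3K_Y-\phi^*A.$$
First-order deformations of the cover are measured by sections of $\cN$ on the
scheme $R$; this is Horikawa's characteristic map \cite{Ho}. Let $\Theta_S$ be
the tangent sheaf of $S$. We shall prove in the next section that
$$h^0(R,\cN)\leq 18+h^0(\Theta_S).\eqno(\ast)$$

{\bf Proposition 3:} {\it Suppose that $(\ast)$ holds for all the models of
Proposition 2. Then the surfaces of genus $g$ with Picard number one and
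$\irr(X)=3$ lie in a countable union of proper subvarieties of the moduli
space.}

\

{\it Proof:} Fix $S$. The data consisting of $X$, the bundle $\cE$, the
divisor $\hat Y\subset\p(\cE)$ and the birational morphism
$\hat Y\rightarrow X$ are parametrized by countably many algebraic families.
Passing to closures and stratifying, we may suppose that the base $W$ of each
family is smooth and irreducible, that the family is flat, and that the points
coming from Proposition 2 are Zariski dense in $W$. Assume that $W$ dominates
the moduli space. Then at one of these points the Kodaira--Spencer map with
values in $H^1(X,\Theta_X)$ has rank 19. Replace $W$ by
$W\times{\rm Aut}^0(S)$, the group acting on the data by pull-back.

Let $f=0$ be a local equation of $\hat Y$, and let $\partial f$ be the
derivative of $f$ along the fibers of $p$. The equations $f=\partial f=0$
define a Cartier divisor $\hat R\subset\hat Y$ whose inverse image on $Y$ is
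$R$. Take a tangent vector $v$ to $W$. Locally over $S$, the first-order
deformation of $P$ is trivial, and that of $\hat Y$ is given by
$f+\varepsilon f_1=0$. The function $f_1$ is well defined modulo
$(f,\partial f)$. So we get a section $c(v)$ in $H^0(\hat R,\cN)$, linear in
$v$. This space equals $H^0(R,\cN)$, as $\hat Y$ has rational singularities.

If $c(v)=0$, the deformation of $\hat Y$ as a scheme over $S$ is locally
trivial. The local trivializations are unique, because $\hat Y$ is reduced and
generically \'etale over $S$, so they glue. The deformation of $X$ is then
trivial on the complement $X^0$ of a finite set. The restriction
$H^1(X,\Theta_X)\rightarrow H^1(X^0,\Theta_X)$ is injective, so the
Kodaira--Spencer class of $v$ vanishes. Thus the Kodaira--Spencer map factors
through $c$.

A vector field $\theta\in H^0(\Theta_S)$ has Kodaira--Spencer class zero. If
$c(\theta)=0$, then $\theta$ lifts to $\hat Y$ and gives a vector field on
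$X^0$, hence on $X$, so $\theta=0$. The image of $c$ therefore has dimension
at least $19+h^0(\Theta_S)$, contrary to $(\ast)$.

\

Let us rewrite $(\ast)$ in a more convenient form. We have $K_Y^2=-n$ and
$K_Y\cdot\phi^*M=(2A-3K)\cdot M$ for $M\in\Pic(S)$. Using Lemma 1 to eliminate
$A^2$, we obtain
$$\chi(R,\cN)=R\cdot\cN-\frac{R\cdot(R+K_Y)}{2}=2n-12+A\cdot K+3K^2.$$
Put $\cL=K_Y-\cN=\phi^*A-2K_Y$, so that
$$\cL+R=\phi^*(A-K)-K_Y.$$
By duality on $R$, the number $u=h^1(R,\cN)$ equals $h^0(R,\cL+R)$. The last
column of the following table gives a bound which implies $(\ast)$.

\begin{center}
\begin{tabular}{c|c|c|c|c}
type & $S$ & $\chi(R,\cN)$ & $h^0(\Theta_S)$ & sufficient bound\\
\hline
(I) & $\p^2$ & 26 & 8 & $u=0$\\
(II) & $\F_2$ & 22 & 7 & $u\leq 3$\\
(III) & $\p^2$ & 21 & 8 & $u\leq 5$\\
(III) & $\F_0,\F_1,\F_2$ & 18 & $\geq 6$ & $u\leq 6$\\
(III) & $\F_3$ & 18 & 8 & $u\leq 8$\\
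(IV) & $\p^2$ & 14 & 8 & $u\leq 12$
\end{tabular}
\end{center}

{\bf 5. Sections on the ramification divisor}

\

The divisor $R$ need not be reduced, and it may contain exceptional curves.
The following lemma controls this.

\

{\bf Lemma 8:} {\it Let $E\subset Y$ be a $(-1)$-curve contained in $R$. Then
$\cN\cdot E\geq 0$ if $S=\p^2$, and $\cN\cdot E\geq -e$ if $S=\F_e$.}

\

{\it Proof:} The curve $E$ is not contracted by $\phi$. Being a ramification
curve of a triple cover, it maps birationally onto its image. Along $\hat R$,
the differential $df:\Theta_P\rightarrow\cN$ kills the vertical tangent
vectors. So it induces a map $\phi^*\Theta_S|_E\rightarrow\cN|_E$. This map
kills $\Theta_E$, and it is non-zero, since $\hat Y$ is smooth at the general
point of the image of $E$.

If $\phi(E)$ is not the negative section of $\F_e$, then global vector fields
span $\Theta_S$ at its general point. So $\cN|_E$ has a non-zero section. If
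$\phi(E)$ is the negative section, we get a non-zero map from its normal
bundle $\cO_{\p^1}(-e)$ to $\cN|_E$.

\

{\bf Lemma 9:} {\it Suppose that $-A$ is nef. Let $Z$ be an effective
$\pi$-exceptional divisor, such that no $(-1)$-curve $E$ with
$\cN\cdot E\leq -2$ lies in both $Z$ and $R$. Then
$$u\leq h^0(Y,\cL+R+Z)+h^1(Y,\cL+Z).$$
The condition on $Z$ is automatic if $S=\p^2$.}

\

{\it Proof:} Let $Z_0$ be the greatest common divisor of $Z$ and $R$. The
kernel of the map
$$\cO_R(\cL+R)\rightarrow\cO_R(\cL+R+Z)$$
is $\cO_{Z_0}(\cL+Z_0)$. The bundle $\cL$ has degree $\leq 0$ on every
component $\Gamma$ of $Z_0$. Indeed, for a $(-1)$-curve we have
$\cL\cdot\Gamma=-1-\cN\cdot\Gamma$, and for the other components
$K_Y\cdot\Gamma\geq 0$ and $\phi^*A\cdot\Gamma\leq 0$. By Lemma 3 the kernel
has no sections, so $u\leq h^0(R,\cL+R+Z)$. The inequality now follows from
the restriction sequence for $R\subset Y$. The last assertion is Lemma 8.

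\

{\bf Proposition 4:} {\it The inequality $(\ast)$ holds for types (I), (II)
and (III).}

\

{\it Proof:} We begin with a remark common to types (I) and (II). In both
cases $\phi^*(-A)=L-\sum k_iE_i$ is nef. In particular $k_i\geq\sum k_j$, the
sum being taken over the points $p_j$ proximate to $p_i$. The numbers
$k_i'=\max(k_i-2,0)$ satisfy the same inequalities. So the class
$$M=L-\sum k_i'E_i$$
is non-negative on the $\pi$-exceptional curves. It is non-negative on the
other curves, because $M-\phi^*(-A)$ is effective and $\pi$-exceptional. Also
$M^2>0$. Hence $h^1(-M)=0$, by the Kawamata--Viehweg vanishing theorem.

\medskip

{\it Type (I).} Here all the $k_i$ are positive, with sum 7. Take
$Z=\sum_{k_i=1}E_i$. Then $\cL+Z=-M$. We have $A-K=2\ell$ and $G=7\ell$, and
$\phi_*Z$ has degree at most 3. Since $2+3<7$, Lemma 4 gives
$h^0(\cL+R+Z)=0$. So $u=0$ by Lemma 9.

\medskip

{\it Type (II).} Take $Z=2\sum_{k_i=0}E_i$. The components of $Z$ are
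orthogonal to $\phi^*F$. So the $(-1)$-curves among them have
$\cN\cdot E=-3$, and by Lemma 8 they are not in $R$. Thus Lemma 9 applies.

We have $a(\sigma)=0$, $a(F)=1$ and $-K=2\sigma+4F$. Hence $a(A-K)=3$ and
$a(G)=10$. If $k_i=0$, then $\phi_*E_i$ is a multiple of $F$, the coefficient
being $\sigma\cdot\phi_*E_i=-c_i$. By (2) we get $a(\phi_*Z)\leq 2$, and Lemma
4 gives $h^0(\cL+R+Z)=0$.

Next, $\cL+Z=-M-Z'$, where $Z'=E_{i_1}+\dots+E_{i_s}$ is the sum of the $E_i$
with $k_i=1$, taken in the order of the blow-ups. Note that $s\leq 3$, since
$n=4$ and $\sum k_i=6$. As $h^1(-M)=0$, we have
$h^1(\cL+Z)\leq h^0(Z',-M)$. The sheaf $\cO_{Z'}(-M)$ has a filtration with
quotients
$$\cO_{E_{i_l}}(-M-E_{i_1}-\dots-E_{i_{l-1}}).$$
No $E_j$ which occurs in this twist has $p_j$ equal or infinitely near to
$p_{i_l}$. So the twist is trivial, and each quotient has $h^0=1$. We conclude
that $u\leq 3$.

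\medskip

{\it Type (III).} Here $\cL=-2K_Y$, $A-K=-K$ and $G=-3K$, and $a(-K)>0$. For
integers $b_i\geq 0$, not all zero, the bundle $-\sum b_iE_i$ has $h^0=0$ and
$h^2=1$. So Riemann--Roch gives
$$h^1\Big(-\sum b_iE_i\Big)=\sum\frac{b_i(b_i+1)}{2}-1.\eqno(3)$$

If $S=\F_3$, take $Z=0$. Lemmas 4 and 9, together with (3), give $u\leq 8$.

For the other surfaces, Lemma 8 shows that $R$ contains no $(-1)$-curve,
because $\cN=3K_Y$ has degree $-3$ on such a curve. Choose $j$ with
$a(\phi_*E_j)$ maximal, and take $Z=K_Y-E_j$, the sum of the other two $E_i$.
The three divisors $\phi_*E_i$ add up to $G$, so $a(\phi_*E_j)\geq a(-K)$.
This means that $a(-K+\phi_*Z)\leq a(G)$, so $h^0(\cL+R+Z)\leq 1$ by Lemma 4.
By (3), $h^1(\cL+Z)=4$. Hence $u\leq 5$.

\

For type (IV) the class $-A$ is not nef, and we use instead Castelnuovo's
classical argument on the growth of a linear series.

\

{\bf Proposition 5:} {\it The inequality $(\ast)$ holds for type (IV).}

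\

{\it Proof:} Write $E=E_1$ and $H=\phi^*\ell=L-11E$. The classes $H,E$ form a
basis of $\Pic(Y)$, with
$$H^2=3,\qquad H\cdot E=11,\qquad E^2=-1,\qquad R\sim 3H+E.$$

Let us first show that $R$ is reduced and irreducible. Suppose that
$R=R_1+R_2$, with $R_i\sim a_iH+m_iE$ effective and non-zero. Then
$0\leq a_i\leq 3$ and $3a_i+11m_i=H\cdot R_i\geq 0$, so $m_i\geq 0$. Since
$m_1+m_2=1$, we may assume that $R_1\sim tH$ with $1\leq t\leq 3$. The space
$H^0(\cE(-3))$ embeds in $H^0(K_Y)=\C$, so $\cE(-4)$ has no sections. Neither
does $\cE^\vee(t)=\cE(t-10)$. It follows that $R_1$ is the pull-back of a
plane curve. But a ramification divisor cannot contain such a pull-back,
because its multiplicities are smaller than the ramification indices.

So $R$ is an integral curve of arithmetic genus 63, mapping birationally onto
a plane curve of degree 20. Put
$$u_t=h^0(R,tH-E),$$
so that $u=u_4$. The degree of $tH-E$ on $R$ is $20t-32$. For $t=8$ it exceeds
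$2\cdot 63-2$, so $u_8=66$. By Lemma 4 and (3),
$$u_3\leq h^0(Y,3H-E)+h^1(Y,-2E)=2.$$

Suppose that $u_4\geq 13$, and fix a non-zero section $s$ of $4H-E$ on $R$.
Choose general coordinates $(x:y:z)$ on the plane. The line $z=0$ cuts out 20
distinct smooth points on $R$, at which $s$ and $y$ do not vanish and which
are separated by $x/y$. For $t\geq 4$, divide the sections of $tH-E$ on $R$ by
$sy^{t-4}$ and evaluate at these points. We get subspaces
$U_t\subset\C^{20}$, of dimension $u_t-u_{t-1}$, with
$$1\in U_t,\qquad U_{t+1}\supset U_t+\frac{x}{y}\,U_t.$$
The function $x/y$ generates the algebra $\C^{20}$. So
$\dim U_{t+1}>\dim U_t$ unless $U_t=\C^{20}$. Since $\dim U_4\geq 11$, we
obtain
$$u_8\geq 13+12+13+14+15=67,$$
a contradiction. Hence $u\leq 12$.

\

{\it Proof of Theorem 2:} A very general K3 surface $X$ of genus $g$ has
Picard number one. As recalled in the Introduction, $\irr(X)=2$ for $g=2$ and
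$\irr(X)\geq 3$ for $g\geq 3$, while $\irr(X)=3$ for $g=3,4,6$ by \cite{Mo}.
Let $g=5$ or $g\geq 7$. Propositions 4 and 5 verify the assumption of
Proposition 3, so $X$ has no rational map of degree three to the plane. Thus
$\irr(X)\geq 4$. For $g\leq 14$, the opposite inequality is proved in
\cite{MR}.

\begin{thebibliography}{BDELU}

\bibitem[BDELU]{BDELU} F. Bastianelli, P. De Poi, L. Ein, R. Lazarsfeld,
B. Ullery, Measures of irrationality for hypersurfaces of large degree,
Compos. Math. 153 (2017), 2368--2393.

\bibitem[BCCD]{BCCD} D. Bejleri, N. Chen, B. Church, K. DeVleming,
Irrationality and Noether--Lefschetz loci in the moduli space of K3 surfaces,
arXiv:2611.14294.

\bibitem[CE]{CE} G. Casnati, T. Ekedahl, Covers of algebraic varieties I,
J. Algebraic Geom. 5 (1996), 439--460.

\bibitem[CM]{CM} N. Chen, O. Martin, A primer on measures of irrationality,
arXiv:2509.03783.

\bibitem[FPV]{FPV} D. Faenzi, F. Polizzi, J. Vall\`es, Triple planes with
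$p_g=q=0$, arXiv:1605.02102.

\bibitem[Ho]{Ho} E. Horikawa, On deformations of holomorphic maps I,
J. Math. Soc. Japan 25 (1973), 372--396.

\bibitem[HJY]{HJY} S. Huang, Z. Jiang, X. Yang, Degree of irrationality of
abelian surfaces, arXiv:2609.02169.

\bibitem[Hu]{Hu} D. Huybrechts, Lectures on K3 surfaces, Cambridge University
Press, 2016.

\bibitem[KM]{KM} J. Koll\'ar, S. Mori, Birational geometry of algebraic
varieties, Cambridge University Press, 1998.

\bibitem[Ma]{Ma} O. Martin, The degree of irrationality of most abelian
surfaces is 4, arXiv:1911.00296.

\bibitem[Mi]{Mi} R. Miranda, Triple covers in algebraic geometry,
Amer. J. Math. 107 (1985), 1123--1158.

\bibitem[Mo]{Mo} F. Moretti, The polarized degree of irrationality of K3
surfaces, preprint, 2023.

\bibitem[MR]{MR} F. Moretti, A. Rojas, On the degree of irrationality of low
genus K3 surfaces, arXiv:2401.03821.

\bibitem[Sm]{Sm} G. Smith, Tilt stability and the degree of irrationality of
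surfaces on threefolds, arXiv:1907.13084.

\end{thebibliography}

\end{document}
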